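# The Lindelöf hypothesis on average for adjoint $L$-functions on $\mathrm{GL}_3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lindelöf hypothesis in mean square, in the spectral aspect, for the degree eight adjoint $L$-functions of cusp forms for $\mathrm{SL}_3(\mathbb Z)$. We also obtain asymptotic formulae for the first two moments of their central values. The method is to recognize a sum of Poincaré series on $\mathrm{SL}_3$ as a sum over the lattice points of the minimal nilpotent orbit of $G_2$.

## 1. Introduction

The adjoint $L$-function of a cusp form on $\mathrm{GL}_n$ is $L(s,\pi,\mathrm{Ad})=L(s,\pi\times\tilde\pi)/\zeta(s)$. Its value at $s=1$ gives the arithmetic weight in the Kuznetsov formula. Its values on the critical line measure the equidistribution of the mass of the cusp form against degenerate Eisenstein series.

For $\mathrm{SL}_3(\mathbb Z)$ there are about $T^5$ cusp forms with spectral parameter of size $T$, and their adjoint $L$-functions have degree $8$ and conductor about $T^6$. Buttcane and Zhou [BZ] used these $L$-functions to remove the weight from the Kuznetsov formula. They had to rely on the convexity bound, which gives $T^{8+\epsilon}$ for the second moment. They pointed out that the Lindelöf hypothesis on average, which would give $T^{5+\epsilon}$, was the missing input [BZ, §1 and Remark 3.4].

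In this paper we prove that bound, and we evaluate the moment asymptotically at the central point.

The approximate functional equation involves the Fourier coefficients $A_\pi(n,n)$ with $n$ up to $T^3$. This is far beyond the range in which the Kloosterman terms of the Kuznetsov formula can be estimated one at a time, and we do not use Kloosterman sums. We add up the Poincaré series corresponding to the terms of Hundley's Dirichlet series for $L(s,\pi,\mathrm{Ad})$. The result is a lattice sum over the minimal nilpotent orbit of $G_2$. Our main observation is that, for a suitable test function of frequency $T$, a single element $g_T\in G_2(\mathbb R)$ turns the summand into a function that is smooth uniformly in $T$. The norm of the sum can then be computed by reduction theory for $G_2(\mathbb Z)$.

The link between the adjoint $L$-function and $G_2$ is due to Ginzburg [G], and our lattice sum is an incomplete version of his Eisenstein series. The relation between the minimal orbit of $G_2$ and the nilpotent cone of $\mathfrak{sl}_3$ appears in [LeS] and [BK]. Bounding a moment by applying Bessel's inequality to a period follows a well-known pattern; see [BR]. Our test function is built in the Kirillov model, in the spirit of [JNe] and [NV], and Lemma 5.3 uses the thickening of orbits familiar from [EM].

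### 1.1. Moments on $\mathrm{GL}_2$ and $\mathrm{GL}_3$

On $\mathrm{GL}_2$ the adjoint $L$-function is the symmetric square. The Lindelöf hypothesis in mean square was proved by Luo and Sarnak [LuS] in the spectral aspect and by Iwaniec and Michel [IM] in the level aspect. Short spectral intervals are treated in [KY] and [BF].

On $\mathrm{GL}_3$ the closest results concern the first moment of the degree six symmetric square $L$-function. It was evaluated by Blomer and Comtat [BC] in the level aspect and by Linn [Lin] in the spectral aspect. For the adjoint $L$-function on $\mathrm{GL}_3$ in the spectral aspect, we know of no earlier bound of Lindelöf strength and no earlier asymptotic formula for a central moment.

### 1.2. Cusp forms for $\mathrm{SL}_3(\mathbb Z)$ and the main theorems

Throughout, $\sum_\pi$ runs over the cuspidal automorphic representations of $\mathrm{PGL}_3(\mathbb A_{\mathbb Q})$ that are unramified at every prime. The Hecke–Maass cusp forms correspond to those that are spherical at infinity. Let $\mu_\pi=(\mu_1,\mu_2,\mu_3)$, with $\mu_1+\mu_2+\mu_3=0$, be the infinitesimal character of $\pi$, and put $\omega_\pi=L(1,\pi,\mathrm{Ad})^{-1}$.

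By unitarity, the numbers
$$p_2=-\tfrac12(\mu_1^2+\mu_2^2+\mu_3^2),\qquad p_3=-i\mu_1\mu_2\mu_3$$
are real. The walls $\mu_i=\mu_j$ correspond to the curve $4p_2^3=27p_3^2$. For a function $h$ on $\mathbb R^2$ we put $h_T(\pi)=h(p_2/T^2,p_3/T^3)$.

**Theorem 1.1.** *There is an absolute constant $C$ such that for $T\ge3$ and $t\in\mathbb R$,*
$$\sum_{\|\mu_\pi\|\le T}\omega_\pi\,|L(\tfrac12+it,\pi,\mathrm{Ad})|^2\ll(1+|t|)^C\,T^5(\log T)^8 .$$
*Consequently, for every $\epsilon>0$,*
$$\sum_{\|\mu_\pi\|\le T}|L(\tfrac12+it,\pi,\mathrm{Ad})|^2\ll_\epsilon(1+|t|)^C\,T^{5+\epsilon}.$$

**Theorem 1.2.** *There are absolute constants $c_0,c>0$ with the following property. If $h\in C_c^\infty(\mathbb R^2)$ is real and supported away from the walls, then*
$$\sum_\pi\omega_\pi h_T(\pi)L(\tfrac12,\pi,\mathrm{Ad})^k=c_0T^5\,\mathcal M_k(T)\Big(\int_{\mathbb R^2}h+O_h\big((\log T)^{-c}\big)\Big)$$
*for $k=0,1,2$, where*
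$$\mathcal M_0=1,\qquad \mathcal M_1=3\zeta(\tfrac32)\log T,\qquad \mathcal M_2=\frac{9\,\zeta(2)\zeta(3)\zeta(\frac32)^4}{\zeta(6)}(\log T)^3 .$$

These are the orders of growth predicted by random matrix theory for a symplectic family. By the Cauchy–Schwarz inequality, $L(\frac12,\pi,\mathrm{Ad})\neq0$ for a proportion $\gg1/\log T$ of the family, counted with the weights $\omega_\pi$.

By positivity, Theorem 1.1 and the upper bound for $k=2$ in Theorem 1.2 hold for the Hecke–Maass cusp forms alone. The asymptotic formulae are proved for all archimedean types taken together; the method does not separate them.

Below, $A$ denotes an arbitrarily large constant and $C$ a sufficiently large one. Both may change from line to line.

## 2. The adjoint $L$-function and the group $G_2$

### 2.1. Dirichlet series and functional equation

Write $L(s,\pi,\mathrm{Ad})=\sum\lambda_\pi(n)n^{-s}$. Hundley's formula [BZ, Theorem 2.5] can be written as
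$$L(s,\pi,\mathrm{Ad})=\zeta(2s)\zeta(3s)\sum_n\frac{\lambda^\#_\pi(n)}{n^s},\qquad 
\lambda_\pi^\#(n)=\sum_{\substack{kd^2l_1^3l_2^3=n\\(l_1,l_2)=1}}A_\pi(kdl_2^3,kdl_1^3).\tag{2.1}$$
It is an identity in the Satake parameters, so it also holds for Eisenstein series. The numbers $\lambda^\#_\pi(n)$ are real.

For cuspidal $\pi$ the completed $L$-function is entire and invariant under $s\mapsto1-s$; see [BZ, Theorem 2.4], [HZ], and, for all cuspidal representations, [Y]. Put $\mathcal L_\pi(z)=L(\frac12+z,\pi,\mathrm{Ad})$. Then
$$\mathcal L_\pi(-z)=\gamma_\pi(z)\mathcal L_\pi(z),\qquad \gamma_\pi(z)=\prod_{j=1}^8\frac{\Gamma_{\mathbb R}(\frac12+z+\nu_j)}{\Gamma_{\mathbb R}(\frac12-z+\nu_j)}.$$
The multiset $\{\nu_j\}$ is stable under complex conjugation. Two of the $\nu_j$ lie in $\{0,1\}$, and the other six have absolute values $|\mu_i-\mu_k|+O(1)$ with $i\ne k$.

If $\pi_\infty$ is tempered, then $\Re\nu_j\ge0$ and we put $\vartheta=0$. Otherwise $\Re\mu_\pi=(\vartheta,-\vartheta,0)$ with $0<\vartheta\le5/14$ by [BB]. In that case one $\nu_j$ equals $-2\vartheta$ and the others have real part at least $-\vartheta$. With $z_\pi=2\vartheta-\frac12$, Stirling's formula gives
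$$(z-z_\pi)\gamma_\pi(z)\ll T^{6\Re z}(1+|z|)^C\qquad(0\le\Re z\le3,\ \|\mu_\pi\|\le T).\tag{2.2}$$
If all $|\mu_i-\mu_k|\asymp T$ and $T$ is large, then $\pi_\infty$ is tempered and
$$\gamma_\pi(z)\ll T^{6\Re z}(1+|z|)^C\qquad(-\tfrac14\le\Re z\le3).\tag{2.3}$$

### 2.2. The minimal orbit

Let $G$ be the split real Chevalley group of type $G_2$. Let $\mathfrak g_{\mathbb Z}\subset\mathfrak g$ be a Chevalley lattice with root vectors $X_\gamma$, and let $|\cdot|$ be the norm for which the Chevalley basis is orthonormal. We write $g\cdot X$ for the adjoint action. The simple roots are $\alpha$ (short) and $\beta$ (long), and the highest root is $\theta=3\alpha+2\beta$. Let $\mathbf t(a,b)$ be the torus element on which $\alpha,\beta$ take the values $a,b$.

The long roots generate $H=\mathrm{SL}_3(\mathbb R)$, with Lie algebra $\mathfrak h$, and $H\cap G(\mathbb Z)=\Gamma=\mathrm{SL}_3(\mathbb Z)$. We identify
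$$X_\beta=E_{12},\qquad X_{3\alpha+\beta}=E_{23},\qquad X_\theta=E_{13}.$$
For $l=(l_1,l_2)$ put
$$C_l=l_1^3X_\beta+l_1^2l_2X_{\alpha+\beta}+l_1l_2^2X_{2\alpha+\beta}+l_2^3X_{3\alpha+\beta}.$$
We choose signs so that $\exp(xX_{-\alpha})\cdot X_{3\alpha+\beta}=C_{(x,1)}$, and we put $X_0=C_{(1,1)}$.

Let $\mathfrak n$ be the Heisenberg algebra spanned by the $C_l$ and $X_\theta$. It is the nilradical of the parabolic subalgebra $\mathfrak p$ normalizing $\mathbb RX_\theta$. Let $\mathfrak g=\bigoplus_{|j|\le3}\mathfrak g_j$ be the grading by the coefficient of $\alpha$, and put $\mathfrak q=\bigoplus_{j\ge0}\mathfrak g_j$. Thus $\mathfrak g_3=\mathbb RE_{23}+\mathbb RE_{13}$.

The minimal orbit $\mathcal O=G\cdot X_\theta$ has dimension $6$ and contains no short root vector. The set $\mathcal O\cup\{0\}$ is a closed cone.

**Lemma 2.1.** *The set $(\mathcal O\cup\{0\})\cap\mathfrak p$ is the union of the planes $\mathbb RC_l+\mathbb RX_\theta$. In particular it lies in $\mathfrak n$.*

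*Proof.* Each of these planes is conjugate to $\mathfrak g_3$, whose nonzero elements are $H$-conjugate to $E_{13}$.

Conversely, since the cone is closed, the lowest component of an element of $\mathcal O$, for the grading by any cocharacter, is again in $\mathcal O$. If $X\in\mathcal O\cap\mathfrak p$ had a nonzero Levi component, that component would be conjugate to a multiple of $X_\alpha$. So $X\in\mathfrak n$.

The component of $X$ in the span of the $C_l$ is a binary cubic form. If it is not a cube, it has a simple real root. It is then conjugate to an element whose lowest component in $\bigoplus\mathfrak g_j$ is a multiple of $X_{\alpha+\beta}$, which is again impossible. ∎

Let $N\subset H$ be the upper unipotent group. It fixes $X_{\alpha+\beta}$ and $X_{2\alpha+\beta}$, and the $\mathfrak h$-component of $X_0$ is the regular nilpotent matrix $E_{12}+E_{23}$. Hence the stabilizer of $X_0$ in $H$ is $\{n\in N:n_{12}=n_{23}\}$. The orbit $\mathcal O^\circ=H\cdot X_0$ is therefore open in $\mathcal O$. It is disjoint from $\mathfrak h$.

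We also use the seven-dimensional representation of $G$. It has coordinates $v_0,v_{\pm1},v_{\pm2},v_{\pm3}$ of weights $0,\pm(2\alpha+\beta),\pm(\alpha+\beta),\pm\alpha$, and $G(\mathbb Z)$ preserves $\mathbb Z^7$. The nonzero orbits of $G$ are the level sets of
$$q(v)=v_0^2+v_1v_{-1}+v_2v_{-2}+v_3v_{-3},$$
and $H$ is the stabilizer of the basis vector $e_0$ of weight zero.

## 3. The proof of the main theorems

Put $P(z)=(1-4z^2)^2$ and $\mathcal D=P(d/dr)$. For a smooth function $w(r)$ that vanishes for large $r$, define
$$U_w(x)=x^{-1/2}(\mathcal Dw)(\log x),\qquad S_\pi(w)=\sum_n\lambda_\pi(n)U_w(n),\qquad S^\#_\pi(w)=\sum_n\lambda^\#_\pi(n)U_w(n).$$
The purpose of $\mathcal D$ is that, for compactly supported $w$,
$$\int_0^\infty U_w(x)\,\frac{dx}x=\int_0^\infty U_w(x)\,dx=0.\tag{3.1}$$

Fix a smooth function $\chi$ equal to $0$ for $r\le-1$ and to $1$ for $r\ge-\frac12$. By (2.1),
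$$S_\pi(w)=S_\pi^\#(w^\flat),\qquad w^\flat(r)=\chi(r)\sum_{k,l\ge1}\frac{w(r+\log k^2l^3)}{k\,l^{3/2}}.$$
Fix also an even, nonnegative, smooth function $\varpi$ supported in $[-1,1]$ with $\sum_{j\in\mathbb Z}\varpi(r-j)=1$. Put $\hat\varpi(z)=\int\varpi(r)e^{zr}dr$ and $w_T(r)=\int_{r-3\log T}^\infty\varpi$. Mellin inversion gives
$$S_\pi(w_T)=\frac1{2\pi i}\int_{(3)}P(z)\mathcal L_\pi(z)T^{3z}\hat\varpi(z)\frac{dz}z.\tag{3.2}$$

Call $w$ *$(T,B)$-admissible* if it is supported in $[-1,3\log T+2]$ and its derivatives of order at most $A_0$ are bounded by $B$. Here $A_0$ is a large absolute constant. The following theorem is proved in Sections 4 and 5.

**Theorem 3.1.** (a) *If $w$ is $(T,B)$-admissible, then*
$$\sum_{\|\mu_\pi\|\le T}\omega_\pi|S^\#_\pi(w)|^2\ll B^2T^5\log T.$$
(b) *The formulae of Theorem 1.2 hold for every real $h\in C_c^\infty(\mathbb R^2)$ when $L(\frac12,\pi,\mathrm{Ad})$ is replaced by $2S_\pi(w_T)$.*

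The next lemma handles weights that depend on $\pi$.

**Lemma 3.2.** *Let $0\le\eta\le2$. For $\pi$ in a set on which $\|\mu_\pi\|\ll T$, let $k_\pi(z)$ be holomorphic on $\eta\le\Re z\le3$. Suppose that $|k_\pi(z)|\le T^{3\Re z}K(\Im z)$ there, with $K$ rapidly decreasing. Then*
$$\Big(\sum_\pi\omega_\pi\Big|\int_{(3)}P\mathcal L_\pi k_\pi\,dz\Big|^2\Big)^{1/2}\ll (T^5\log T)^{1/2}\int_{\mathbb R}K(\tau)\Big((1+|\tau|)^C+\min(\log T,|\tau|^{-1})\Big)d\tau .$$

*Proof.* Write $\tau=\Im z$. On $\Re z=3$ we have
$$P(z)\mathcal L_\pi(z)=S_\pi(e^{-zr}w_T)+\sum_{j\ge3\log T-2}S_\pi\big(e^{-zr}(1-w_T)\varpi(r-j)\big).$$
In the first term, move the contour to $\Re z=\eta$. By partial summation in $k$, the function $(e^{-zr}w_T)^\flat$ is $(T,B)$-admissible with $B\ll(1+|\tau|)^C+\min(\log T,|\tau|^{-1})$.

In the $j$-th term, stay on $\Re z=3$. The $\flat$-transform is then $(T_j,B)$-admissible with $T_j\asymp e^{j/3}$ and $B\ll(1+|\tau|)^Ce^{-3j}$.

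Now apply Minkowski's inequality and Theorem 3.1(a), and note that $\sum_jT^9e^{-3j}e^{5j/6}j^{1/2}\ll(T^5\log T)^{1/2}$. ∎

*Proof of Theorem 1.1.* Put $\eta=1/\log T$ and let $|z_0-it|=\eta$. The polynomial $Q_\pi(z)=z^2-z_\pi^2$ is even. The residue theorem and the functional equation give
$$(Q_\pi P\mathcal L_\pi)(z_0)=\frac1{2\pi i}\int_{(3)}P\mathcal L_\pi k_\pi\,dz,$$
where
$$k_\pi(z)=Q_\pi(z)\Big(\frac{T^{3(z-z_0)}\hat\varpi(z-z_0)}{z-z_0}+\gamma_\pi(z)\frac{T^{-3(z+z_0)}\hat\varpi(z+z_0)}{z+z_0}\Big).$$
By (2.2), Lemma 3.2 applies on $2\eta\le\Re z\le3$ with
$$K(\tau)\ll(\log T)(1+|\tau|)^C\big(1+\big||\tau|-|t|\big|\big)^{-A}.$$
Hence $\sum_{\|\mu_\pi\|\le T}\omega_\pi|(Q_\pi P\mathcal L_\pi)(z_0)|^2\ll(1+|t|)^CT^5(\log T)^4$.

The geometric mean of $|Q_\pi|$ on the circle $|z_0-it|=\eta$ is at least $\eta^2$, and $|P(it)|\ge1$. Since $\log|P\mathcal L_\pi|$ is subharmonic, $|\mathcal L_\pi(it)|^2$ is at most $\eta^{-4}$ times the mean of $|Q_\pi P\mathcal L_\pi|^2$ on that circle. This proves the first bound. The second follows from $L(1,\pi,\mathrm{Ad})\ll T^\epsilon$ [Li]. ∎

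*Proof of Theorem 1.2.* On the support of $h_T$ the bound (2.3) holds. By the functional equation and (3.2),
$$\mathcal L_\pi(0)-2S_\pi(w_T)=\frac1{2\pi i}\int_{(3)}P(z)\mathcal L_\pi(z)\,T^{3z}\hat\varpi(z)\,\frac{\gamma_\pi(z)T^{-6z}-1}{z}\,dz.$$
Since $\gamma_\pi(0)=1$, the last fraction is holomorphic at $0$. By (2.3) and the maximum principle, it is $O((1+|z|)^C)$ on $0\le\Re z\le3$. Lemma 3.2 with $\eta=0$ gives
$$\sum_\pi\omega_\pi|h_T(\pi)|\,|\mathcal L_\pi(0)-2S_\pi(w_T)|^2\ll T^5(\log T)(\log\log T)^2.$$
The theorem now follows from Theorem 3.1(b) and the Cauchy–Schwarz inequality. ∎

## 4. Poincaré series

Let $\psi(n)=e(n_{12}-n_{23})$ for $n\in N$. Let $y(y_1,y_2)\in H$ be the diagonal matrix on which the two simple roots of $H$ take the values $y_1,y_2$, and put $y(r)=y(r,r)$. Near the identity of $N\backslash H$ we use the representatives $y(\rho)u$, where
$$u=y(e^\sigma,e^{-\sigma})\exp(u_1E_{21})\,\bar n,\qquad \bar n=\exp\big(u_2(E_{21}-E_{32})+u_3E_{31}\big).$$
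Put $y_1=\rho e^\sigma$ and $y_2=\rho e^{-\sigma}$.

Identify $H$ with $\mathrm{PGL}_3(\mathbb R)$, and embed $\mathrm{GL}_2(\mathbb R)$ in the upper left corner. The points with $\bar n=1$ form an open subset of $(N\cap\mathrm{GL}_2)\backslash\mathrm{GL}_2(\mathbb R)$. If $dp$ is the invariant measure on that quotient, then the invariant measure on $N\backslash H$ is $(y_1y_2^2)^{-1}dp\,du_2\,du_3$.

We use two facts about the Whittaker model of a generic irreducible unitary representation of $H$.

- The norm $\|W\|^2=\int|W(p)|^2dp$ is $H$-invariant [Ba].
- Every smooth $\psi$-equivariant function on $\mathrm{GL}_2(\mathbb R)$ with compact support modulo $N$ is the restriction of a smooth Whittaker function [J, Proposition 5].

Fix a real $g\in C_c^\infty(\mathbb R^2)$. Let $0<\delta<\frac12$ and $T\ge\delta^{-2}$, and introduce the coordinates
$$\xi=(\delta^{-1}\log\rho,\ \delta T\sigma,\ \delta^2T^3u_1,\ T^2u_2,\ T^3u_3).$$
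Let $W_0$ be a fixed bump function of $(\xi_1,\xi_2,\xi_3)$, multiplied by a constant so that $\|W_0\|=1$. Let $\phi_0$ be the Schwartz function with
$$\int\phi_0(\xi_4,\xi_5)\exp\Big(-\frac{ip_2\xi_4}{2\pi}-\frac{ip_3\xi_5}{4\pi^2}\Big)d\xi_4\,d\xi_5=g(p_2,p_3),$$
and let $\phi$ be $\phi_0$ cut off smoothly at distance $\delta^{-1}$ from the origin. Our test function is
$$f(n\,y(\rho)u)=T^{5/2}\psi(n)\,y_1y_2^2\,W_0(\xi_1,\xi_2,\xi_3)\,\phi(\xi_4,\xi_5),$$
extended by zero. Its norm on $N\backslash H$ satisfies $\|f\|^2=c'\int g^2+O(\delta)$, with $c'>0$ absolute.

For generic unitary $\pi_\infty$ put
$$J_\pi=\sup_W\frac{|\langle W,f\rangle_{N\backslash H}|^2}{\|W\|^2},$$
where $W$ runs over the Whittaker model.

**Proposition 4.1.** *We have $T^5J_\pi=g_T(\pi)^2+O_{A,g}\big(\delta^{1/2}(1+\|\mu_\pi\|/T)^{-A}\big)$.*

For $m=(m_1,m_2)\in\mathbb N^2$ and admissible $w$, define
$$\mathcal P_m(h)=\frac1{m_1m_2}\sum_{\gamma\in N(\mathbb Z)\backslash\Gamma}f(y(m)\gamma h),\qquad 
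\Theta_w=\sum_{\substack{k,d,l_1,l_2\ge1\\(l_1,l_2)=1}}U_w(kd^2l_1^3l_2^3)\,\mathcal P_{(kdl_2^3,\,kdl_1^3)}.$$
These are smooth, compactly supported functions on $\Gamma\backslash H$. If an automorphic form $F$ in $\pi$ has Whittaker function $W$, then unfolding gives $\langle F,\mathcal P_m\rangle=A_\pi(m)\langle W,f\rangle$. The spectral decomposition and (2.1) therefore give
$$\langle\Theta_w,\Theta_{w'}\rangle=c''\sum_\pi\omega_\pi J_\pi\,S^\#_\pi(w)\overline{S_\pi^\#(w')}+\mathcal E(w,w'),\tag{4.1}$$
with $c''>0$ absolute.

Here $\mathcal E$ is the analogous integral over the generic Eisenstein spectrum. Up to absolute constants, the weight $\omega_\pi^{-1}$ is replaced in it by
$$L(1,\pi',\mathrm{Ad})\,|L(1+3it,\pi')|^2\qquad\text{or}\qquad\prod_{i<j}|\zeta(1+\mu_i-\mu_j)|^2.$$
The first expression belongs to $\pi=\pi'|\cdot|^{it}\boxplus|\cdot|^{-2it}$, with $\pi'$ cuspidal of level one on $\mathrm{PGL}_2$. The second belongs to the minimal parabolic Eisenstein series. For this comparison of automorphic and Whittaker norms, see [JNu, §4] and [FLO, Appendix A].

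Fix $w_*$ supported in $(-\frac12,\frac12)$ and equal to $1$ near $0$. Then $S^\#_\pi(w_*)=1$ and $\Theta_{w_*}=\mathcal P_{(1,1)}$.

**Lemma 4.2.** *For $w=w_*$ and $w=w_T^\flat$ we have $\mathcal E(w,w)\ll T^{-1+\epsilon}$.*

The geometric side of (4.1) is evaluated in Section 5, with the following result.

**Theorem 4.3.** *Let $w$ be $(T,B)$-admissible, and put*
$$I(w)=\frac{\zeta(2)\zeta(3)}{\zeta(6)}\int_{\mathbb R}\Big|\sum_{k\ge1}k^{-3/2}\,\mathcal Dw(r+\log k)\Big|^2dr .$$
*Then*
$$\|\Theta_w\|=I(w)^{1/2}\|f\|+O(\delta^{-C}B),\qquad \langle\Theta_w,\mathcal P_{(1,1)}\rangle=\mathcal Dw(0)\|f\|^2+O(\delta^{-C}BT^{-1/2}).$$

*Proof of Theorem 3.1.* (a) We may assume that $T$ is large. Choose $g$ with $g_T(\pi)\ge1$ for $\|\mu_\pi\|\le T$, and let $\delta$ be a small constant. Then $J_\pi\gg T^{-5}$ for these $\pi$. Since $I(w)\ll B^2\log T$, the claim follows from (4.1) by positivity.

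(b) Every $h$ is a difference of two squares in $C_c^\infty(\mathbb R^2)$, so we may assume $h=g^2$. The function $w^\flat_T$ is admissible with $B\ll\log T$, and
$$\mathcal Dw_T^\flat(r)=\tfrac12\zeta(\tfrac32)(3\log T-r)+O(1)\qquad(0\le r\le3\log T+1).$$
Hence $2\mathcal Dw_T^\flat(0)=\mathcal M_1+O(1)$ and $2I(w^\flat_T)^{1/2}=\mathcal M_2^{1/2}+O(\log T)$.

For $k=0,1,2$, apply (4.1), Lemma 4.2 and Theorem 4.3 to the pairs $(w_*,w_*)$, $(w_T^\flat,w_*)$ and $(w_T^\flat,w_T^\flat)$ respectively. Replacing $T^5J_\pi$ by $h_T(\pi)$ costs $O(\delta^{1/2}T^5(\log T)^{k+1})$, by Proposition 4.1 and part (a) applied on dyadic ranges of $\|\mu_\pi\|$. Take $\delta=(\log T)^{-4}$ for $k=0,1$. For $k=2$, take $\delta$ to be a small negative power of $\log T$. ∎

### 4.1. The spectral weight

*Proof of Proposition 4.1.* Let $D_2,D_3$ be the central elements of the enveloping algebra that have eigenvalues $-p_2$ and $ip_3$. Their leading terms are $\frac12\sum E_{ij}E_{ji}$ and $\det(E_{ij})$. Being central, they may be applied as left derivatives.

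On $\psi$-equivariant functions, the left derivatives along $E_{12},E_{23},E_{13}$ are the scalars $2\pi i,-2\pi i,0$. The left derivatives along $E_{21}$, $E_{31}$ and $E_{21}-E_{32}$ are, respectively,
$$y_1\partial_{u_1},\qquad y_1y_2\partial_{u_3},\qquad \mathcal G=(y_1-y_2)\partial_{u_1}+y_2(\partial_{u_2}-u_1\partial_{u_3}).$$
Order the monomials of $D_j$, which have weight zero, so that the upper triangular factors act first and the diagonal ones last. We obtain
$$\begin{aligned}D_2&=2\pi i\,\mathcal G+Q_2,\\ D_3&=4\pi^2y_1y_2\partial_{u_3}+(2\pi i\,\rho\partial_\rho+Q_0)\,y_1\partial_{u_1}+Q_1\mathcal G+Q_3,\end{aligned}\tag{4.2}$$
where $Q_j$ is a fixed polynomial of degree at most $j$ in $\rho\partial_\rho$ and $\partial_\sigma$.

For bounded $(\xi_1,\xi_2,\xi_3)$ we have $y_i=1+O(\delta)$. Moreover, each of the operators
$$T^{-1}\rho\partial_\rho,\quad T^{-1}\partial_\sigma,\quad T^{-2}(y_1-y_2)\partial_{u_1},\quad T^{-2}u_1\partial_{u_3},\quad T^{-3}(2\pi i\,\rho\partial_\rho+Q_0)y_1\partial_{u_1}$$
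is $\delta$ times a differential operator in $\xi$ whose coefficients are bounded together with their derivatives.

It follows that $(T^{-j}D_j)^kf$ has the same support and the same order of magnitude as $f$, with rapid decay in $(\xi_4,\xi_5)$. Apply the Cauchy–Schwarz inequality in $p$ and integrate over $(u_2,u_3)$. This gives $\langle W,(T^{-j}D_j)^kf\rangle\ll_kT^{-5/2}\|W\|$. Moving $D_j$ onto $W$, we get
$$T^5J_\pi\ll R^{-A},\qquad R=1+\|\mu_\pi\|/T.\tag{4.3}$$

Next regard $W_0$ as a smooth vector of $\pi_\infty$. By the definition of $f$,
$$T^5J_\pi=\Big\|\int\phi(\xi_4,\xi_5)\,\pi(\bar n)^{-1}W_0\,d\xi_4\,d\xi_5\Big\|^2.$$
On $\bar n=1$, the first equation of (4.2) determines $\mathcal GW_0$ from the restriction of $W_0$. The second then determines $\partial_{u_3}W_0$, and hence $\partial_{u_2}W_0$. This holds for either sign of $y_1$ and $y_2$, so both derivatives vanish off the support of the bump function. The estimates above give
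$$\Big\|T^{-2}\Big(\pi(E_{21}-E_{32})-\frac{ip_2}{2\pi}\Big)W_0\Big\|+\Big\|T^{-3}\Big(\pi(E_{31})-\frac{ip_3}{4\pi^2}\Big)W_0\Big\|\ll\delta R^3.$$
For real $\lambda$, unitarity gives $\|\pi(\exp Z)W_0-e^{i\lambda}W_0\|\le\|(\pi(Z)-i\lambda)W_0\|$. Therefore
$$(T^5J_\pi)^{1/2}=|g_T(\pi)|+O(\delta R^3).$$
Combining this with (4.3) proves the proposition. ∎

### 4.2. The continuous spectrum

*Proof of Lemma 4.2.* By (4.3) we may restrict to $\|\mu_\pi\|\le T^{1+\epsilon}$. This part of the Eisenstein spectrum has measure $O(T^{3+\epsilon})$. On it $J_\pi\ll T^{-5}$, and the weights are $O(T^\epsilon)$ by [HL], [HR] and the classical lower bound for $\zeta(1+it)$. This settles the case $w=w_*$.

It remains to show that the integral of $|S_\pi(w_T)|^2$ is $O(T^{4+\epsilon})$. We use (3.2), in which $P$ has a double zero at $z=\frac12$.

For the maximal parabolic series the adjoint $L$-function is
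$$\zeta(s)\,L(s,\pi',\mathrm{Ad})\,L(s+3it,\pi')\,L(s-3it,\pi').$$
Move the contour to $\Re z=\epsilon$; the range $|\Im z|>T^\epsilon$ is negligible. Convexity gives $|L(s,\pi',\mathrm{Ad})|^2\ll T^{1+\epsilon}$. The spectral large sieve [DI, Theorem 2] gives the standard bound $\sum_{\pi'}|L(s\pm3it,\pi')|^4\ll T^{2+\epsilon}$. Integrating over $t$ gives $O(T^{4+\epsilon})$.

For the minimal parabolic series the $L$-function is $\zeta(s)^2\prod_{i\ne j}\zeta(s+\mu_i-\mu_j)$. The set where some $|\mu_i-\mu_j|\le T^\epsilon$ has measure $O(T^{1+\epsilon})$, and on it we use the trivial bound $|S_\pi(w_T)|^2\ll T^{3+\epsilon}$. The rest has measure $O(T^{2+\epsilon})$. There we move the part $|\Im z|\le\frac12T^\epsilon$ of the contour to $\Re z=\epsilon$, meeting no pole, and Weyl's bound for $\zeta$ gives $|S_\pi(w_T)|^2\ll T^{2+\epsilon}$. ∎

## 5. Proof of Theorem 4.3

We may assume $B=1$. In this section implied constants may grow like a fixed power of $\delta^{-1}$. With this convention $f\ll T^{9/2}$ and $\int_{N\backslash H}|f|\ll T^{-9/2}$.

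### 5.1. A sum over the minimal orbit

Write $U=U_w$ and $\Theta=\Theta_w$. Define $\Psi_U$ on $\mathcal O^\circ$ by
$$\Psi_U(h^{-1}\cdot X_0)=\int_0^\infty U(r)f(y(r)h)\frac{dr}{r^2}\qquad(h\in H),$$
and extend it by zero to $\mathfrak g$. This is well defined, because $y(r)$ normalizes the stabilizer of $X_0$ and $\psi$ is trivial on that stabilizer. Since $y(\nu)\cdot X_0=\nu X_0$, we have
$$\Psi_U(\nu X)=\Psi_{\nu^{-1}U(\nu\,\cdot)}(X)\qquad(\nu>0).\tag{5.1}$$

For a rational line $\ell\subset\mathcal O\cup\{0\}$ put
$$\Theta_\ell(h)=\sum_{X\in\ell\cap\mathfrak g_{\mathbb Z}}\Psi_U(h^{-1}\cdot X).$$
All lattice sums below converge absolutely, by Lemma 5.2.

**Lemma 5.1.** *We have $\Theta=\sum_\ell\Theta_\ell$ and $\int_{\Gamma\backslash H}\sum_\ell|\Theta_\ell|^2=I(w)\|f\|^2$. Moreover,*
$$\sum_{\ell\subset\mathfrak n}\Theta_\ell(h)=\sum_{\substack{k,d,l_1,l_2\ge1\\(l_1,l_2)=1}}\frac{U(kd^2l_1^3l_2^3)}{m_1m_2}\sum_{\pm,\pm}f\big(y(\pm m_1,\pm m_2)h\big),\tag{5.2}$$
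*where $m=(kdl_2^3,kdl_1^3)$.*

*Proof.* By Lemma 2.1, the lattice points of $\mathcal O^\circ\cap\mathfrak n$ are the $X=dC_l+zX_\theta$ with $d\ge1$, $z\in\mathbb Z$, and $l_1,l_2$ coprime nonzero integers. Put $r_i=dl_i^3$ and $R=r_1r_2$. Then $X=y(r_1,r_2)\exp(zE_{12}/R)\cdot X_0$, so
$$\Psi_U(h^{-1}\cdot X)=\int_0^\infty U(r)\,e\Big(-\frac{rz}R\Big)f\Big(y\Big(\frac r{r_1},\frac r{r_2}\Big)h\Big)\frac{dr}{r^2}.\tag{5.3}$$
Poisson summation in $z$ restricts $r$ to the positive multiples of $|R|$. This gives (5.2).

Let $\Gamma_\infty=N(\mathbb Z)\{y(\pm1,\pm1)\}$. The $\mathfrak h$-component of a lattice point $X\in\mathcal O^\circ$ is a rational regular nilpotent matrix. So there is exactly one $\gamma\in\Gamma_\infty\backslash\Gamma$ with $\gamma\cdot X\in\mathfrak n$. Summing (5.2) over these cosets gives $\Theta=\sum_\ell\Theta_\ell$.

The support of $f$ lies in the part of the open Bruhat cell with positive diagonal. Hence, for given $h$, at most one of the two half-lines of $\ell$ contributes to $\Theta_\ell(h)$. By (5.1),
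$$\sum_\ell|\Theta_\ell(h)|^2=\sum_{X\text{ primitive}}|\Psi_{U^*}(h^{-1}\cdot X)|^2,\qquad U^*(r)=\sum_{k\ge1}\frac{U(kr)}k .$$
The integral over $\Gamma\backslash H$ unfolds to an integral over $N(\mathbb Z)\backslash H$ of the terms $X=dC_l+zX_\theta$ with $l_1,l_2>0$ and $(z,d)=1$.

Replacing $h$ by $nh$ shifts $z$ by $r_1n_{23}-r_2n_{12}$, which is equidistributed modulo $d$. So integration over $N(\mathbb Z)\backslash N$ turns the sum over $z$ into $\frac{\varphi(d)}d\int_{\mathbb R}dz$, where $\varphi$ is Euler's function. Apply Plancherel's theorem to (5.3), and use
$$\int_{N\backslash H}|f(y(y_1,y_2)h)|^2dh=(y_1y_2)^2\|f\|^2.$$
The result is
$$\sum_{d\ge1}\ \sum_{(l_1,l_2)=1}\frac{\varphi(d)}{d^3l_1^3l_2^3}\;\|f\|^2\int_0^\infty|U^*(r)|^2dr=I(w)\|f\|^2.\qquad∎$$

To prove the first formula of Theorem 4.3, it therefore suffices to show that
$$\int_{\Gamma\backslash H}\Big(|\Theta|-\Big(\sum_\ell|\Theta_\ell|^2\Big)^{1/2}\Big)^2\ll1.\tag{5.4}$$

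### 5.2. Rescaling in $G_2$

Split $w$ into the pieces $w(r)\varpi(r-j)$. In §5.2 and §5.4, $U$ and $\Theta$ refer to a single piece. Put $M=e^j$ and $Y=T^3/M$, so that $M\gg1$ and $Y\gg1$. Then $U$ is supported on $r\asymp M$, satisfies (3.1), and has $(r\partial_r)^kU\ll M^{-1/2}$. Only boundedly many derivatives will be used, and this fixes $A_0$.

Define
$$g_T=\exp(X_{-\alpha})\,\mathbf t(T,1),\qquad\Phi(X)=Y^{-3/2}\,\Psi_U(Y^{-1}g_T\cdot X).$$
Then
$$\Theta(h)=Y^{3/2}\sum_{X\in\mathcal O\cap\mathfrak g_{\mathbb Z}}\Phi\big(Y(hg_T)^{-1}\cdot X\big).\tag{5.5}$$

**Lemma 5.2.** *Let $L\subset\mathcal O\cup\{0\}$ be a line or plane through the origin. Then $\Phi|_L$ is a Schwartz function with integral zero. Its seminorms are bounded uniformly in $T$, $M$ and $L$.*

*Proof.* By (3.1) and (5.1), $\int_0^\infty\Phi(\nu X)\nu^kd\nu=0$ for $k=0,1$. So the integral over $L$ vanishes once the Schwartz property is known.

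Put $u_T=g_T^{-1}ug_T$ and $Z=x_1E_{23}+x_2E_{13}$. Since $g_T\cdot Z=T^3(x_1X_0+x_2X_\theta)$, we have
$$\Phi(u_T^{-1}\cdot Z)=\frac1{x_1}\int_0^\infty M^{1/2}U(Mx_1\rho)\;e\Big(-\frac{\rho x_2}{x_1}\Big)\,T^{-9/2}f(y(\rho)u)\frac{d\rho}{\rho^2}\qquad(x_1>0),$$
and $\Phi$ vanishes at all points not of this form. The right side is uniformly Schwartz in $(x_1,x_2,\xi_2,\dots,\xi_5)$, and it is supported where $x_1\asymp1$ and $\xi\ll1$. It remains to control the change of variables.

Let $Z_1,\dots,Z_4$ be the images under $g_T^{-1}$ of
$$T^{-1}\operatorname{diag}(1,-2,1),\qquad T^{-2}(E_{21}-E_{32}),\qquad T^{-3}E_{21},\qquad T^{-3}E_{31}.$$
The element $\exp(-X_{-\alpha})$ adds a nonzero multiple of $X_{-\alpha}$ to the diagonal matrix, and it fixes $E_{32}$ and $E_{31}$. It sends $E_{21}$ to a combination of the $X_{-\beta-k\alpha}$, $0\le k\le3$, with all coefficients nonzero. In the image of $E_{21}-E_{32}$ the component in $\mathfrak g_{-3}$ cancels, because $E_{21}-E_{32}$ is orthogonal to $X_0$ for the Killing form. Finally, $\mathbf t(T,1)^{-1}$ acts on $\mathfrak g_k$ by $T^{-k}$.

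It follows that the $Z_i$ are polynomials in $T^{-1}$. Their lowest components are independent of $T$, and are nonzero multiples of
$$X_{-\alpha},\qquad X_{-2\alpha-\beta},\qquad E_{32},\qquad E_{31}.$$
Hence $u_T^{\pm1}$ and its $\xi$-derivatives are bounded. Direct computation in $H$ shows that the four vectors $(\partial_{\xi_i}u_T)u_T^{-1}$ are obtained from the $Z_i$ by a bounded matrix with bounded inverse.

Up to such matrices, the differential of $(x,\xi)\mapsto u_T^{-1}\cdot Z$ has the columns $E_{23}$, $E_{13}$ and $[Z_i,Z]$. The lowest components of the last four lie in $\mathfrak g_2,\mathfrak g_1,\mathfrak g_0,\mathfrak g_0$. They are fixed nonzero multiples of
$$x_1X_{2\alpha+\beta},\quad x_1X_\alpha\pm x_2X_{\alpha+\beta},\quad x_1(E_{33}-E_{22})-x_2E_{12},\quad x_2(E_{33}-E_{11})-x_1E_{21}.$$
So the differential has a block triangular $6\times6$ minor of size $\asymp x_1^4\asymp1$, and its entries are $O(1+|x_2|)$. All derivatives of the inverse map along $L$ therefore grow at most polynomially in $x_2$.

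Finally, $|u_T^{-1}\cdot Z|\asymp1+|x_2|$, so the support of $\Phi$ is closed in $\mathfrak g$ and contained in $\mathcal O^\circ$. The lemma follows. ∎

### 5.3. Reduction theory

Say that $v\in\mathbb Z^7$ has *type* $i\in\{1,2,3\}$ if $i$ is the least index with $v_{-i}\ne0$, and type $4$ if there is no such index. Put
$$\mathcal N_1=1,\qquad\mathcal N_2=\frac{a^2b}T\mathbf 1_{ab\ll T},\qquad\mathcal N_3=\frac{a^2b^2}T\mathbf 1_{a\ll T},\qquad\mathcal N_4=\frac{a^4b^2}{T^2}.$$

**Lemma 5.3.** *There is a fixed compact set $\mathcal C\subset G$ with the following property. Let $E\ge0$ be a measurable function on $\Gamma\backslash H$. Suppose that $E(h)\le a^{10}b^6R_i(a,b)$ whenever*
$$\gamma hg_T\in\mathbf t(a,b)\,\mathcal C,\qquad\gamma\in G(\mathbb Z),\qquad a,b\ge1,\tag{5.6}$$
*and $\gamma e_0$ has type $i$. Then*
$$\int_{\Gamma\backslash H}E\ll\sum_{i=1}^4\int_1^\infty\!\!\int_1^\infty R_i\,\mathcal N_i\,\frac{da\,db}{ab}.$$

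*Proof.* Identify $H\backslash G$ with the quadric $q=1$ by $g\mapsto g^{-1}e_0$. We have $|g_T^{-1}e_0|\asymp T$. Fix a compact neighbourhood $\mathcal U$ of the identity in $G$. The invariant measures on the level sets of $q$ are homogeneous of degree $5$, and $G$ is transitive on the nonzero vectors of each level set. By compactness of the unit sphere, the image of $g_T\mathcal U$ in $H\backslash G$ has measure $\gg T^5$.

Choose a measurable set $\mathcal U'\subset\mathcal U$ such that $g_T\mathcal U'$ maps bijectively onto this image. Define $\tilde E(hg_Tu')=E(h)$ for $u'\in\mathcal U'$, and $\tilde E=0$ elsewhere. Then
$$T^5\int_{\Gamma\backslash H}E\ll\int_{\Gamma\backslash G}\tilde E=\int_{G(\mathbb Z)\backslash G}\ \sum_{\gamma\in G(\mathbb Z)/\Gamma}\tilde E(\gamma^{-1}g)\,dg.$$
A Siegel set is contained in $\{\mathbf t(a,b):a,b\ge1\}\,\mathcal C_0$ with $\mathcal C_0$ compact, and the Haar measure on it has density $a^{-10}b^{-6}$ with respect to $da\,db/ab$. Put $\mathcal C=\mathcal C_0\mathcal U^{-1}$. Each nonzero term then satisfies (5.6). Distinct cosets give distinct vectors $v=\gamma e_0\in\mathbb Z^7$, and these satisfy
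$$q(v)=1,\qquad v_0\ll T,\qquad v_{\pm j}\ll Ta_j^{\pm1},\qquad(a_1,a_2,a_3)=(a^2b,ab,a).$$
We must show that there are $O(T^5\mathcal N_i)$ such vectors of type $i$. For $i=4$ this is clear. For $i\le3$ there are none unless $a_i\ll T$.

Fix $v^-=(v_{-1},v_{-2},v_{-3})\ne0$. Let $D$ be the greatest common divisor of its entries, and suppose that $V=\max_ka_k|v_{-k}|$ is attained at $k=j$. The equation $q(v)=1$ determines $v_j$. It also imposes a congruence modulo $|v_{-j}|$ on the three remaining variables, whose ranges have length $\gg|v_{-j}|$. The number of solutions of this congruence is $v_{-j}^2$ times the number of square roots of $1$ modulo $D$, hence $O(v_{-j}^2D^{1/2})$. So $v^-$ has
$$O\big(T^3a_1a_2a_3\,D^{1/2}/V\big)$$
completions.

For $i=1,2$, the number of $v^-$ of type $i$ with given $D$ and with $V\le V_0$ is $O\big((V_0/D)^{4-i}/(a_i\cdots a_3)\big)$. Summing over $D$ and over dyadic $V_0\ll T$ gives $O(T^5)$ for $i=1$ and $O(T^4a_1)$ for $i=2$. For $i=3$ we have $V=a_3D$, and there are $O(T/a_3)$ choices of $v^-$. This gives $O(T^4a_1a_2/a_3)$. ∎

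### 5.4. Pointwise bounds

Assume (5.6), say $\gamma hg_T=\mathbf tc$ with $\mathbf t=\mathbf t(a,b)$. Relabel the lattice points and lines in (5.5) by means of $\gamma$. The term belonging to $X$ is then $Y^{3/2}\Phi(Yc^{-1}\mathbf t^{-1}\cdot X)$, and $\Phi\circ c^{-1}$ also satisfies Lemma 5.2. We estimate
$$E_1=\Big|\sum_{\ell\ne\mathbb RX_\theta}\Theta_\ell(h)\Big|,\qquad E_2=\Big(\sum_{\ell\ne\mathbb RX_\theta}|\Theta_\ell(h)|^2\Big)^{1/2}.$$
Put $\kappa=a^3b/Y$ and $\mathfrak m(x)=\min(x,1/x)$.

**Lemma 5.4.** *If $\gamma e_0$ has type $i$, then $E_1^2+E_2^2\ll a^{10}b^6R_i$, where*
$$R_1=R_2=\frac{\mathfrak m(\kappa)}{ab}+\frac1{Y^{1/3}a^2b^{2/3}},\qquad R_3=\frac{\mathfrak m(\kappa)}{ab^2}+\frac1{Ya^2b^3},\qquad R_4=\frac{\mathfrak m(b/Y)}{a^6b^2}.$$

*Proof.* Write $\|X\|=Y|\mathbf t^{-1}\cdot X|$, and note that $Y^3=a^{10}b^6/(ab^3\kappa^3)$. If $X$ is a primitive vector on $\ell$, then
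$$\Theta_\ell(h)\ll Y^{3/2}\,\mathfrak m(\|X\|)^A.$$
This follows from Lemma 5.2, using Poisson summation when $\|X\|\le1$. We divide the points $X\notin\mathbb RX_\theta$ into three classes.

*Points in $\mathfrak n$.* These are the $dC_l+zX_\theta$ with $l\in\mathbb P^1(\mathbb Z)$ and $d\neq0$. We have
$$\|X_\theta\|=\frac1{b\kappa},\qquad\|C_l\|\asymp L_l:=\frac{(a|l_1|+|l_2|)^3}\kappa\ge\frac1\kappa .$$
For fixed $l$, the sum of $\Phi$ over $d\ne0$ and $z$ is $O(b\kappa\,\mathfrak m(L_l)^A)$. If $L_l\ge1$, this follows from rapid decay. If $L_l\le1$, apply Poisson summation to the whole plane and to the line $d=0$; both zero frequencies vanish by Lemma 5.2.

There are $O((\kappa L)^{2/3}/a)$ points $l$ with $l_1\neq0$ and $L_l\le L$. So this class contributes to $Y^{-3/2}E_1$ at most
$$\ll b\kappa\big(\mathfrak m(\kappa)^A+\kappa^{2/3}/a\big).\tag{5.7}$$
Without cancellation, the sum of $(1+\|X\|)^{-A}$ for fixed $l$ is $O(b\kappa L_l^{-1}(1+L_l)^{-A})$. Summing over all $l$, and over the $l$ with $l_1\ne0$, gives respectively
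$$\ll b\kappa^2\min(1,\kappa)^A\qquad\text{and}\qquad\ll b\kappa^2a^{-2}\min(1,b/Y)^A.\tag{5.8}$$
These expressions bound the corresponding contributions to $Y^{-3}E_2^2$.

*Points outside $\mathfrak q$.* By Lemma 2.1 these also lie outside $\mathfrak p$, so $\|X\|\ge Y\max(a,b)$. There are $O((1+Ra^3b^2)^{14})$ lattice points with $\|X\|\le R$. Hence any set of points on which $\|X\|\gg(Yab)^{1/3}$ contributes $O((Yab)^{-A})$ to $E_1$ and $E_2$. We call such a set negligible. In particular, the present class is negligible.

*Points in $\mathfrak q\setminus\mathfrak n$.* The component of such an $X$ in $\mathfrak g_0\cong\mathfrak{gl}_2$ is nilpotent and not upper triangular. It is made upper triangular by an element $\iota$ of the group $\mathrm{SL}_2(\mathbb Z)\subset\Gamma$ attached to $\beta$. The bottom row $(j_1,j_2)$ of $\iota$ is unique up to sign, and $j_1\ne0$. By Lemma 2.1, $\iota\cdot X=dC_l+zX_\theta$ with $dl_1\neq0$.

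The Iwasawa decomposition gives $\iota\mathbf t\in\exp(\mathbb RX_\beta)\,\mathbf t(a',b')\,\mathrm{SO}(2)$, where
$$\frac1{b'}=j_1^2b+\frac{j_2^2}b\ge b,\qquad a'^2b'=a^2b.$$
In particular $\|X\|\gg Y/b'\ge Yb$.

Suppose that $\|X\|\le YR$. Then $b\le1/b'\ll R$, so there are $O(R^C)$ choices for $(j_1,j_2,d,l_1)$. Given these, there are $O(R^Ca)$ choices for $l_2$ and $O(R^Ca^3)$ for $z$. So this class contributes to $E_1$ and $E_2$ at most
$$\ll(Yb)^{-A}a^4.\tag{5.9}$$

The estimates (5.7)–(5.9) prove the lemma for types 1 and 2. For the other types we need the following fact, stated in the original labelling.

($*$) *Let $\gamma'\in G(\mathbb Z)$ satisfy $X_\theta\gamma'e_0=0$. Then the terms of (5.5) with $\gamma'\cdot X\in\mathfrak n$ sum to zero, unless $Y|(\gamma'hg_T)^{-1}\cdot X_\theta|\gg1$.*

To see this, note that $\gamma'^{-1}\cdot X_\theta$ annihilates $e_0$. So it is a primitive nilpotent element of $\mathfrak{sl}_3(\mathbb Z)$. It has rank one, because $E_{12}+E_{23}\notin\mathcal O$ by Lemma 2.1. It is therefore $\Gamma$-conjugate to $E_{13}$. After translating $h$ by $\Gamma$, we may assume that $\gamma'$ fixes $X_\theta$, and hence preserves $\mathfrak n$. The sum in question is then (5.2). If it is nonzero, then $y(\pm m_1,\pm m_2)h$ lies in the support of $f$ for some $m$ with $m_1m_2\gg M$. Since $u_T^{\pm1}$ is bounded, we get $|(hg_T)^{-1}\cdot X_\theta|\asymp m_1m_2T^{-3}\gg Y^{-1}$. This proves ($*$).

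*Type 3.* Consideration of weights shows that $X_\theta\gamma e_0=0$. The line $\mathbb RX_\theta$ contributes nothing, because $\mathfrak h$ is disjoint from $\mathcal O^\circ$. By ($*$), the points in $\mathfrak n$ contribute nothing to $E_1$ unless $b\kappa\ll1$. In that case the first expression in (5.8) is $O(1)$, so it also bounds their contribution to $Y^{-3}E_1^2$. Together with (5.9), this gives $R_3$.

*Type 4.* Now all of $\mathfrak g_3$ annihilates $\gamma e_0$, so the points with $l_1=0$ contribute nothing. For $E_2^2$, use the second expression in (5.8) for the points in $\mathfrak n$. The count leading to (5.9) shows that the points in $\mathfrak q\setminus\mathfrak n$ contribute $O((Yb)^{-A}a^4)$ to $E_2^2$. Both bounds are $O(a^{10}b^6R_4)$.

It remains to show that $E_1\ll(Yab)^{-A}$. By ($*$), the points in $\mathfrak n$ contribute only if $a^3b^2\ll Y$. They then satisfy $\|X\|\ge Y/b\gg(Yab)^{1/3}$, so they are negligible.

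For the points attached to a given $\iota$, apply ($*$) with $\gamma'=\iota\gamma$; the vector $\iota\gamma e_0$ again has type 4. These points contribute only if $a'^3b'^2\ll Y$. Since
$$a'^3b'^2=a^3b^2(b'/b)^{1/2}\ge a^3b^2b',$$
they then satisfy $\|X\|\gg Y/b'\gg\max(Y,a^3b^2)$. So they too are negligible. ∎

### 5.5. Conclusion

We integrate the bounds of Lemma 5.4 against $\mathcal N_i\,da\,db/ab$.

- For $i=1$, the inequality $\mathfrak m(\kappa)\le\kappa^{1/4}$ gives $O(Y^{-1/4})$.
- For $i=2,3$, the first term of $R_i\mathcal N_i$ is at most $a\,\mathfrak m(\kappa)/T$. Its integral is $\ll T^{-1}\int_1^\infty\min(1,Y/a^3)\,da\ll Y^{1/3}/T=M^{-1/3}$. The second term contributes $O(Y^{-1/3})$.
- For $i=4$, the integral is $O(T^{-2})$, which is $O(M^{-1/3})$.

The total for one piece of $w$ is therefore $O(Y^{-1/4}+M^{-1/3})$.

Now return to the whole of $w$. For any choice of $\gamma$ in (5.6), the triangle inequality gives
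$$\Big||\Theta(h)|-\Big(\sum_\ell|\Theta_\ell(h)|^2\Big)^{1/2}\Big|\le E_1+E_2,$$
and both $E_1$ and $E_2$ are subadditive in $w$. By Lemma 5.3 and Minkowski's inequality, the square root of the left side of (5.4) is
$$\ll\sum_{\substack{M=e^j\\1\ll M\ll T^3}}\Big((M/T^3)^{1/8}+M^{-1/6}\Big)\ll1.$$
This proves the first formula of Theorem 4.3.

For the second formula, unfold $\langle\Theta,\mathcal P_{(1,1)}\rangle=\int_{N(\mathbb Z)\backslash H}\Theta\bar f$. By (5.2) and orthogonality of the characters of $N(\mathbb Z)\backslash N$, the points $X\in\mathfrak n$ contribute exactly $U_w(1)\|f\|^2=\mathcal Dw(0)\|f\|^2$.

On the support of $f$ we may take $h=ny(\rho)u$ with $n$ bounded. The element $\exp(-X_{-\alpha})$ preserves $\mathfrak n\subset\mathfrak q$ and commutes with $y(\rho)$, so $g_T^{-1}hg_T$ is bounded. Thus
$$\exp(-X_{-\alpha})\,hg_T=\mathbf t(T,1)\,c$$
with $c$ bounded. The estimates of §5.4 for the points outside $\mathfrak n$ apply with $a=T$ and $b=1$. They show that these points contribute $O(Y^{-A}T^4)$ to each piece of $\Theta(h)$, and hence $O(T^4)$ in total. Since $\int_{N\backslash H}|f|\ll T^{-9/2}$, their contribution to the inner product is $O(T^{-1/2})$. ∎
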